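\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,mathtools}
\usepackage{fullpage}
\def\ZZ{\mathbb{Z}} \def\QQ{\mathbb{Q}} \def\RR{\mathbb{R}}
\def\CC{\mathbb{C}} \def\FF{\mathbb{F}} \def\PP{\mathbb{P}}
\def\DD{\mathbb{D}} \def\Gm{\mathbb{G}_{\mathrm m}}
\def\OO{\mathcal{O}} \def\cP{\mathcal{P}} \def\cF{\mathcal{F}}
\def\alg{\mathrm{alg}} \def\tran{\mathrm{tran}} \def\an{\mathrm{an}}
\def\e{\varepsilon}
\def\dpl{(\kern-.2em(} \def\dpr{)\kern-.2em)}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ord}{ord}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\title[A Wilkie type theorem in every characteristic]{Algebraic points and the Tate uniformization: a Wilkie type theorem in every characteristic}
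\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analog of Wilkie's conjecture, in all dimensions, for the sets existentially definable from the Tate uniformization of an elliptic curve. The number of algebraic points in the transcendental part of such a set is polynomial in their degree and logarithmic height. The constants do not depend on the coefficients or on the field; in particular they are the same for all $\QQ_p$ and all $\FF_{p^f}\dpl t\dpr$. The main step is a B\'ezout theorem of Khovanskii type, valid over every non-archimedean field, whose proof uses periodicity and tropical geometry in place of differential equations.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a polylogarithmic counting theorem for rigid analytic sets which holds with one pair of constants over non-archimedean fields of all characteristics. The sets in question are built from the Tate uniformization, the basic example of a transcendental map defined over $\ZZ\dpl t\dpr$. We first recall the archimedean situation.

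\subsection{Wilkie's conjecture}
Let $X\subset\RR^k$ be definable in an o-minimal structure, and let $X^\tran$ be what remains of $X$ after all connected infinite semialgebraic subsets are removed. Building on \cite{BP}, Pila and Wilkie \cite{PW} showed that $X^\tran$ has $O_{X,\e}(H^\e)$ rational points of height at most $H$. This cannot be improved for general analytic sets. Wilkie conjectured a much better bound for sets defined from the exponential function. The conjecture was proved for restricted elementary functions in \cite{BN}, and in full by Binyamini, Novikov and Zak \cite{BNZ}.

\begin{thm}[\cite{BNZ}]
If $X$ is definable in $\RR_{\exp}$, then the number of rational points of height at most $H$ in $X^\tran$ is bounded by a polynomial in $\log H$.
\end{thm}

Both proofs rest on Khovanskii's theorem \cite{Kho}, which bounds the number of isolated solutions of a Pfaffian system by a polynomial in the degrees, independently of the coefficients.

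Binyamini and Kato \cite{BK} proved the bound $O(H^\e)$ for affinoid spaces over $\ZZ\dpl t\dpr$, specialized to any local field, and proposed to look for polylogarithmic theorems in that setting. What has been missing is a substitute for Khovanskii's theorem.

\subsection{Our main result}\label{sub-main}
Let $K$ be an algebraically closed complete non-archimedean field. Fix $q\in K$ with $0<|q|<1$, and normalize the valuation $v$ by $v(q)=1$. Let $E=\Gm^\an/q^\ZZ$ be the Tate curve \cite{Tate} and $\pi\colon\Gm^\an\to E^\an$ its uniformization. We identify $\pi(u)$ with its pair of Weierstrass coordinates $(\pi_1(u),\pi_2(u))\in\PP^1\times\PP^1$. Thus
$$
\pi_1(u)=\sum_{j\in\ZZ}\frac{q^ju}{(1-q^ju)^2}-2\sum_{j\ge1}\frac{q^j}{(1-q^j)^2}.
$$
Let $M_{n,m}=(\Gm^n\times(\PP^1)^m)^\an$, with coordinates $(u,w)$. For an integer $R\ge1$ we put
$$
\Omega_R=\{(u,w)\in M_{n,m}\mid |v(u_i)|\le R\ \text{ for } i=1,\ldots,n\}.
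$$

\begin{dfn}\label{dfn-tate}
(1) A \emph{Tate set of degree $d$} in $M_{n,m}$ is the preimage under
$$
\iota\colon M_{n,m}\longrightarrow(\PP^1)^{3n+m},\qquad (u,w)\longmapsto(u,\pi(u_1),\ldots,\pi(u_n),w)
$$
of a closed algebraic set defined by equations of degree at most $d$ in each factor.

(2) A set $X\subset K^k$ is \emph{Tate-definable} if it is the image under $(u,w)\mapsto(w_1,\ldots,w_k)$ of
$$
\{(u,w)\in Y\cap\Omega_R\mid w\in K^m\text{ and }\psi(w)\text{ holds}\}.
$$
Here $Y\subset M_{n,m}$ is a Tate set of degree $d$, and $\psi$ is a Boolean combination of $s$ inequalities $|P|\le|Q|$ with $P,Q\in K[w]$ of degree at most $d$. We say that $X$ has \emph{format} $n+m+s$, \emph{degree} $d$ and \emph{radius} $R$.
\end{dfn}

These are the sets existentially definable, with parameters, in the valued field $K$ expanded by the restriction of $\pi$ to a fundamental annulus. An \emph{algebraic arc} is the image of a non-constant analytic map from a closed disc to an algebraic curve in $K^k$. We write $X^\alg$ for the union of the algebraic arcs contained in $X$, and $X^\tran=X\setminus X^\alg$.

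We first state the result for rational points over local fields. Let $(F,F_0)$ be either $(\QQ_p,\QQ)$ or $(\FF_{p^f}\dpl t\dpr,\FF_{p^f}(t))$, and let $r_F$ be the cardinality of the residue field of $F$. Assume that $F\subset K$ and $q\in F$. Let $X^\tran(F_0,H)$ be the set of points of $X^\tran\cap F_0^k$ whose coordinates have height at most $H$. A rational function of degree $j$ has height $r_F^{\,j}$.

\begin{thm}\label{thm-local}
For every $\cF$ there are constants $C,\kappa$, depending only on $\cF$, such that for all $F,K,q$ as above and every Tate-definable set $X$ of format $\cF$, degree $d$ and radius $R$,
$$
\#X^\tran(F_0,H)\le C\big(dR\,(1+\log_{r_F}H)\big)^\kappa .
$$
\end{thm}

Our main result also covers algebraic points and infinite residue fields. Let $F_0$ be either $\QQ$ with the $p$-adic absolute value, $|p|=1/p$, or $\Bbbk(t)$ with the $t$-adic absolute value, $\log|t|=-1$, where $\Bbbk$ is any field. Let $K$ be a valued extension of $F_0$, and let $q\in K$ be arbitrary with $0<|q|<1$. For an integer $g\ge1$ and a real number $h\ge0$, let $X^\tran(g,h)$ be the set of $x\in X^\tran$ such that $[F_0(x):F_0]\le g$ and the absolute logarithmic Weil height of $(1:x)$ is at most $h$. Put
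\begin{equation}\label{eq-T}
T=\left\lceil\frac{g(1+h)}{\log|q|^{-1}}\right\rceil .
\end{equation}

\begin{thm}\label{thm-main}
For every $\cF$ there are constants $C,\kappa$, depending only on $\cF$, such that for all $F_0,K,q$ as above and every Tate-definable set $X$ of format $\cF$, degree $d$ and radius $R$,
$$
\#X^\tran(g,h)\le C\,(dRgT)^\kappa .
$$
\end{thm}

Since the dependence on $R$ is polynomial, one can also count on the whole torus.

\begin{cor}\label{cor-torus}
Let $V\subset E^n$ be a closed subvariety over $K$, defined by equations of degree at most $d$ in each Weierstrass coordinate, which contains no translate of an elliptic curve. The number of $u\in(K^\times)^n$ of degree at most $g$ and logarithmic height at most $h$ with $\pi(u)\in V$ is at most $C(dgT)^\kappa$, where $C,\kappa$ depend only on $n$.
\end{cor}

A power of $T$ is needed here, as one sees by taking $V=\{0\}$ and $q=p$ or $q=t$.

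\subsection{The B\'ezout theorem}
The counting theorems are deduced from the following analog of Khovanskii's theorem, in which no heights appear.

\begin{thm}\label{thm-bezout}
For all $n,m$ there are constants $C,\kappa$ such that, for every $K$ and $q$, a Tate set of degree $d$ in $M_{n,m}$ has at most $CR^nd^\kappa$ isolated points in $\Omega_R$.
\end{thm}

The set may also have components of positive dimension, or be arbitrarily close to one that does. All the constants in this paper are effectively computable.

\subsection{Comparison with earlier work}
Bounds of the form $O(H^\e)$ were proved for subanalytic sets over $\QQ_p$ in \cite{CCL}, uniformly for large residue characteristic in \cite{CFL}, and for affinoid spaces over all local fields in \cite{BK}. The last result is applied to unlikely intersections in \cite{BNS}. These theorems concern arbitrary analytic functions, for which no polylogarithmic count can be expected. On a full affinoid, the uniform bound of \cite{BK} carries a power of $r_F$ as a factor; there is no such factor in Theorem~\ref{thm-local}.

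The paper \cite{BK} also shows that, under an overconvergence hypothesis, the rational points lie on one hypersurface of polylogarithmic degree. To turn this into a count one must repeat the construction on the intersection with that hypersurface, and so control the complexity of the intersection. Theorem~\ref{thm-bezout} provides this control.

The closest earlier result is that of Binyamini, Cluckers and Novikov \cite{BCN}. They prove Wilkie type bounds for germs of Pfaffian varieties over the field of convergent complex Laurent series, and of Noetherian varieties over $\CC(t)$, with chains independent of $t$. Their B\'ezout estimates come from complex analysis. Tameness of the Tate uniformization is studied in \cite{EV} by means of Hensel minimality. Mariaule \cite{Mar} obtains effective bounds for certain $p$-adic analytic systems using the tropical analytic geometry of \cite{Rab}. To our knowledge, the literature contains no polynomial B\'ezout bound or Wilkie type theorem in arbitrary dimension that is uniform over fields of all characteristics.

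Our passage from B\'ezout to counting follows the strategy of \cite{BN,BCN}, with Noether normalization used as in \cite{BK}. The use of Siegel's lemma in place of an interpolation determinant is borrowed from Wilkie \cite{Wil} and Habegger \cite{Hab}. Counting zeros by slopes on a skeleton is also an established technique; see for instance \cite{KRZ}.

\subsection{The method and its limits}
Khovanskii's proof uses Rolle's theorem, which fails in positive characteristic. We use only the relation $\pi(qu)=\pi(u)$.

Suppose that a function $f$ has very many zeros on a curve $\Gamma$, where $f$ and $\Gamma$ are both defined in terms of $\pi$. Then $|f|$ must grow very fast along a path in $\Gamma$ that crosses many fundamental annuli. We sample the path at points where some coordinate $u_j$ lies in a fixed class modulo $q^\ZZ$. There $\pi(u_j)$ is constant. So all the samples belong to a single Tate set with one transcendental variable fewer, in which the periods appear as new algebraic coordinates.

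By induction the tropicalization of this set lies in few hyperplanes, and their number does not depend on the length of the path. It follows that two samples have comparable values of $|f|$, which limits the growth.

\begin{rem}
The argument uses that $v$ is injective on $q^\ZZ$; see the proof of Proposition~\ref{prop-clusters}. For this reason it does not treat general abelian varieties, or products of non-isogenous Tate curves. Also, $q$ is an arbitrary parameter but not a coordinate, so modular functions of $q$ are not covered.
\end{rem}

\subsection{Organization of this paper}
Section~\ref{sec-tate} reduces Theorem~\ref{thm-bezout} to transversal systems. Section~\ref{sec-trop} shows that the theorem for a given $n$ bounds the complexity of tropicalizations. Section~\ref{sec-bezout} uses this to carry out the induction on $n$. Section~\ref{sec-interp} constructs hypersurfaces through algebraic points, and Section~\ref{sec-count} completes the proofs of the counting theorems.

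\subsection{Conventions}\label{sub-conv}
\begin{itemize}
\item We write $\poly(\cdot)$ for a polynomial bound that depends only on the numbers of variables and of inequalities involved. It never depends on $K$, on $q$ or on any coefficients. The symbol $\|\cdot\|$ is the maximum norm on $\RR^k$.
\item Points are $K$-points, unless they are called Berkovich points. An affinoid domain is a neighborhood of each of its $K$-points. For irreducible components we refer to \cite{Con}; irreducibility is preserved under extension of the algebraically closed field $K$.
\item The image in $K^D$ of an affinoid space of dimension less than $D$ is nowhere dense. Hence, by Baire's theorem, a countable union of such images has dense complement. We call an application of this fact a \emph{dimension count}.
\end{itemize}

\section{Tate sets}\label{sec-tate}

\subsection{Forms}
A \emph{form of degree $d$} on $M_{n,m}$ is the pullback by $\iota$ of a global section of $\OO(d,\ldots,d)$. The Tate sets of degree $d$ are exactly the common zero sets of families of forms of degree $d$. We will use the following properties.
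\begin{itemize}
\item[(T1)] Forms of degree $d$ are preserved by the translations $u\mapsto q^\lambda u$ with $\lambda\in\ZZ^n$, and by projective transformations of each $w_j$. The set $\Omega_R$ is covered by $R^n$ translates of $\Omega_1$.
\item[(T2)] Fixing the value of some $u_j$, respectively $w_j$, turns a form of degree $d$ into a form of degree $d$ on $M_{n-1,m}$, respectively $M_{n,m-1}$.
\item[(T3)] Each fiber of $\pi_1$ or $\pi_2$ consists of at most three orbits of $q^\ZZ$, and all but finitely many fibers are reduced.
\end{itemize}
Property (T3) holds because the Weierstrass coordinates are separable maps $E\to\PP^1$ of degrees $2$ and $3$.

\subsection{Square systems}
A \emph{square system} on $M_{n,m}$ is a sequence $P_1,\ldots,P_{n+m}$ of forms of the same degree $d$. Let $N_{n,m}(d)$ be the supremum, over all $K$, $q$ and square systems of degree $d$, of the number of isolated zeros in $\Omega_1$ counted with multiplicity. Isolated zeros keep their multiplicities when $K$ is extended. So the supremum may be computed using only fields with $v(K^\times)=\RR$.

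We call a square system \emph{transversal} if all its zeros are simple, and the differentials of $P_1,\ldots,P_{n+m-1}$ are independent at each common zero of these $n+m-1$ forms.

\begin{lem}\label{lem-square}
{\rm (1)} A Tate set of degree $d$ in $M_{n,m}$ has at most $R^nN_{n,m}(d)$ isolated points in $\Omega_R$.

{\rm (2)} The supremum $N_{n,m}(d)$ may be computed using only transversal systems.
\end{lem}

\begin{proof}
(1) Any finitely many isolated points remain isolated zeros of $n+m$ general linear combinations of the defining forms. Now apply (T1).

(2) Consider the zero locus of the universal square system. At an isolated zero of multiplicity $\mu$, it is a complete intersection and is quasi-finite over the space of systems. It is therefore finite and flat of degree $\mu$ near that point. So the number of isolated zeros in $\Omega_1$, with multiplicity, does not decrease under small perturbations.

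The forms of degree $d\ge1$ realize every $1$-jet at every point of $M_{n,m}$. Hence failure of transversality at a given point is a condition of codimension at least $n+m+1$. By a dimension count, transversal systems are dense.
\end{proof}

It follows that Theorem~\ref{thm-bezout} is a consequence of the assertions
$$
N_{n,m}(d)\le\poly(d)\quad\text{for every }m.\eqno{(\mathrm B_n)}
$$

\section{Tropicalization of Tate sets}\label{sec-trop}

\subsection{Situation}
In this section we fix $n$ and assume $(\mathrm B_n)$. We also assume that $v(K^\times)=\RR$. A \emph{hyperplane of height at most $A$} in $\RR^k$ is a set $\{x\mid a\cdot x=b\}$ with $a\in\ZZ^k\setminus\{0\}$, $\|a\|\le A$ and $b\in\RR$.

\subsection{Covering by hyperplanes}
The essential point in the next statement is that the bounds do not depend on $\Lambda$.

\begin{prop}\label{prop-walls}
Let $Y\subset M_{n,m}$ be a Tate set of degree $d$, and let $z=(z_1,\ldots,z_k)$ be $k\ge1$ distinct coordinates among the $w_j$. Let $Y^{<k}$ be the union of the irreducible components of $Y$ of dimension less than $k$. For every integer $\Lambda\ge1$, the set
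$$
\{v(z(p))\mid p\in Y^{<k}\cap\Omega_1\}\cap[-\Lambda,\Lambda]^k
$$
is contained in a union of $\poly(d)$ hyperplanes of height at most $\poly(d)$.
\end{prop}

\begin{proof}
We argue by induction on $k$, for all $K$ and $m$ at once. If $k=1$, then $Y^{<1}$ is the set of isolated points and Lemma~\ref{lem-square} applies.

Let $k\ge2$ and put $z'=(z_1,\ldots,z_{k-1})$. The components of dimension less than $k-1$ are dealt with by the inductive hypothesis for $z'$. Let $Z$ be the union of the components of dimension $k-1$, and let $Y^*$ be the union of all the other components. Then $\dim(Z\cap Y^*)\le k-2$.

Let $B$ be the affinoid domain on which $|v(u_i)|\le1$, $|v(z_i)|\le\Lambda$, and the remaining $w_j$ have absolute value at most $1$. It is a product of closed annuli and discs. Since we may invert any of the remaining $w_j$, it is enough to treat the points of $Z\cap B$.

\medskip\noindent{\sc Step 1.} \emph{The boundary.}
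Let $y$ be a coordinate of $B$ other than $z_1,\ldots,z_{k-1}$, and let $\eta$ be a Berkovich boundary point of the corresponding annulus or disc. There are at most $2(n+m)$ such pairs $(y,\eta)$. Let $K'$ be the completed algebraic closure of $\mathcal H(\eta)$, and let $c\in K'\setminus K$ be the value of $y$ at $\eta$.

Let $W\subset M_{n,m}$ be an irreducible closed analytic subset over $K$. Then $W_{K'}\cap\{y=c\}$ is empty or of pure dimension $\dim W-1$. Indeed, $W_{K'}$ is irreducible, and if $y$ is constant on it then the constant lies in $\PP^1(K)$. Apply this to the components of $Z$ and of $Z\cap Y^*$. It follows that each component of $Z_{K'}\cap\{y=c\}$ has dimension $k-2$ and is not contained in $Y^*_{K'}$. It is therefore a component of the Tate set $Y_{K'}\cap\{y=c\}$.

We apply the inductive hypothesis to this Tate set and to $z'$, for each pair $(y,\eta)$. To the resulting hyperplanes we add those bounding the cube $[-\Lambda,\Lambda]^{k-1}$. This gives an arrangement $\mathcal W$ of $\poly(d)$ hyperplanes of height $\poly(d)$ in $\RR^{k-1}$.

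A Berkovich point $\xi$ of $Z\cap B$ with $y(\xi)=\eta$ lifts to the affinoid space $(Z\cap B)_{K'}\cap\{y=c\}$, in which the $K'$-points are dense. Therefore $v(z'(\xi))$ lies on a hyperplane of $\mathcal W$.

\medskip\noindent{\sc Step 2.} \emph{An equation over each cell.}
The complement of $\mathcal W$ in the cube has $\poly(d)$ connected components, each open and convex. Fix one of them, $\sigma$. It remains to treat the points $p\in Z\cap B$ with $v(z'(p))\in\sigma$.

Let $\Delta\subset\sigma$ be a rational polytope with non-empty interior. The preimage $U_\Delta$ of $\Delta$ under $v$ in $(\Gm^{k-1})^\an$ is a smooth connected affinoid space. Put $Z_\Delta=Z\cap B\cap z'^{-1}(U_\Delta)$. This is a closed analytic subset of a product of $U_\Delta$ with annuli and discs. By Step 1, none of its Berkovich points lies over a boundary point of one of these annuli or discs. So the morphism of affinoid spaces $Z_\Delta\to U_\Delta$ has empty relative boundary. Such a morphism is finite \cite[2.5.8 and 2.5.13]{Ber}.

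Each component of $Z_\Delta$ has dimension $k-1$, and hence maps onto $U_\Delta$. Let $G$ be the product of the distinct minimal polynomials of $z_k$ on these components. Since $\OO(U_\Delta)$ is normal, $G$ is a monic element of $\OO(U_\Delta)[z_k]$. It is a reduced equation of the hypersurface $S_\Delta=z(Z_\Delta)$.

This last property determines the monic polynomial $G$, so these polynomials are compatible as $\Delta$ grows. They define a non-zero Laurent series $G=\sum_\alpha c_\alpha z^\alpha$ which converges for $v(z)\in\sigma\times\RR$. On $\sigma\times\RR$, the concave function
$$
\phi(x)=\min_\alpha\big(v(c_\alpha)+\alpha\cdot x\big)
$$
is locally a minimum of finitely many affine functions. Let $\mathcal A\subset\ZZ^k$ be the set of gradients of $\phi$ on its open domains of linearity.

If $G(z)=0$, the minimum at $x=v(z)$ is attained by at least two exponents. The vertices of the convex hull of these exponents belong to $\mathcal A$. So $x$ lies on a hyperplane
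$$
(\alpha-\beta)\cdot x=v(c_\beta)-v(c_\alpha),\qquad \alpha,\beta\in\mathcal A,\quad\alpha\ne\beta .
$$
It therefore suffices to show that $\mathcal A$ has diameter at most $\poly(d)$.

\medskip\noindent{\sc Step 3.} \emph{The gradient along a segment.}
Let $a\in\ZZ^k\setminus\{0\}$ and $\tau>0$. Suppose that $x$ and $x+\tau a$ lie in open domains of linearity of $\phi$, with gradients $\alpha$ and $\beta$. We claim that
\begin{equation}\label{eq-segment}
|a\cdot(\alpha-\beta)|\le N_{n,m+1}(d+\|a\|+1).
\end{equation}
Choose $\Delta$ so that the segment lies in $\Delta\times\RR$. On the annulus $0\le v(s)\le\tau$, consider the curves
$$
\gamma(s)=\big(s^{a_i}(b_i+b_i's)\big)_{i=1,\ldots,k},\qquad v(b_i)=x_i,\quad v(b_i')\ge x_i+1 .
$$
We have $v(\gamma(s))=x+v(s)a$. On the two boundary circles, $G\circ\gamma$ is dominated by single monomials, of degrees $a\cdot\alpha$ and $a\cdot\beta$. It thus has $|a\cdot(\alpha-\beta)|$ zeros on the annulus, counted with multiplicity.

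For fixed $s$, the linear map $(b,b')\mapsto(\gamma(s),\gamma'(s))$ is invertible. By a dimension count, we can choose $(b,b')$ so that $\gamma$ meets $S_\Delta$ only transversally, at smooth points outside $z(Z_\Delta\cap Y^*)$. All zeros of $G\circ\gamma$ are then simple.

For each zero $s$, choose $p\in Z_\Delta$ with $z(p)=\gamma(s)$. Near $p$ the set $Y$ coincides with $Z_\Delta$, on which $z$ is finite. Hence $(p,s)$ is an isolated point of the Tate set in $M_{n,m+1}$ defined by the equations of $Y$ together with $z=\gamma(s)$. Now \eqref{eq-segment} follows from Lemma~\ref{lem-square}.

\medskip\noindent{\sc Step 4.} \emph{The diameter of $\mathcal A$.}
Suppose that two domains of linearity share a facet, and let $\alpha,\beta$ be their gradients. If $\alpha_i\ne\beta_i$, then the $i$th coordinate direction is transversal to the facet. Applying \eqref{eq-segment} to a short segment in this direction gives $\|\alpha-\beta\|\le\poly(d)$.

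Now let $x,x'$ lie in any two open domains of linearity. Let $l_1,\ldots,l_r$ be the coordinate forms on $\RR^k$ together with the integral linear forms defining $\mathcal W$. Consider the cone of vectors on which each $l_j$ is zero or has the same sign as $l_j(x'-x)$. This cone is pointed. So $x'-x$ is a sum of at most $k$ vectors lying on its extreme rays, and by Cramer's rule each such ray has an integral generator of norm at most $\poly(d)$.

Adding these vectors one at a time gives a path of at most $k$ segments from $x$ to $x'$. Every $l_j$ is monotone along the path, so the path stays in $\sigma\times\RR$. After a small general translation, its vertices lie in open domains of linearity, and it passes between these domains only transversally through facets.

Along a segment with integral direction $a$, the integer $a\cdot\nabla\phi$ decreases strictly at each crossing, by concavity. By \eqref{eq-segment} there are at most $\poly(d)$ crossings. Each changes the gradient by at most $\poly(d)$, which gives the required bound.
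\end{proof}

\subsection{Values over the period lattice}

\begin{prop}\label{prop-clusters}
Let $Y\subset M_{n,m}$ be a Tate set of degree $d$, and let $z_1,\ldots,z_k,y$ be distinct coordinates among the $w_j$, with $k\ge0$. For $R\ge1$, let $\cP$ be the set of $p\in Y\cap\Omega_1$ such that
\begin{itemize}
\item[{\rm(a)}] $z(p)=q^\lambda$ for some $\lambda\in\ZZ^k$ with $\|\lambda\|\le R$, and $y(p)\ne0,\infty$;
\item[{\rm(b)}] $p$ is an isolated point of $Y\cap\{z=z(p)\}$.
\end{itemize}
Then $v(y(\cP))$ is covered by $\poly(d)$ intervals of length at most $\poly(d)\cdot R$.
\end{prop}

\begin{proof}
The set $\cP$ is finite by $(\mathrm B_n)$. If $k=0$ it has at most $\poly(d)$ elements. We proceed by induction on $k$.

By (b), every component of $Y$ through a point of $\cP$ has dimension at most $k$. Apply Proposition~\ref{prop-walls} to the $k+1$ coordinates $(z,y)$, with $\Lambda$ large. This divides $\cP$ into $\poly(d)$ subsets, on each of which a relation
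$$
a\cdot\lambda+a_0\,v(y)=b,\qquad (a,a_0)\in\ZZ^{k+1}\setminus\{0\},\quad \|(a,a_0)\|\le\poly(d)
$$
holds. If $a_0\ne0$, then $v(y)$ is confined on this subset to an interval of length $2k\|a\|R$.

If $a_0=0$ and the subset is non-empty, then $b\in\ZZ$ and the subset lies in
$$
Y'=Y\cap\{z^a=q^b\}.
$$
This is a Tate set of degree $\poly(d)$. Choose $i$ with $a_i\ne0$. On $Y'$, non-zero finite values of the other $k-1$ coordinates of $z$ determine $z_i$ up to finitely many choices. So (a) and (b) hold for $Y'$ with $z_i$ omitted, and the inductive hypothesis applies.
\end{proof}

\section{Proof of the B\'ezout theorem}\label{sec-bezout}

\subsection{Situation}\label{sub-situation}
We prove $N_{n,m}(d)\le\poly(d)$ by induction on $n$, and for fixed $n$ by induction on $m$. For $n=0$ this is the classical B\'ezout inequality $N_{0,m}(d)\le m!\,d^m$. So let $n\ge1$, and assume $(\mathrm B_{n-1})$ as well as the bound for $N_{n,m-1}$. We put $N_{n,-1}=0$.

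By Lemma~\ref{lem-square}, it suffices to bound the number $\nu$ of zeros in $\Omega_1$ of a transversal system $P_1,\ldots,P_{n+m}$ of degree $d$, over a field with $v(K^\times)=\RR$. Let $\Gamma\subset M_{n,m}$ be the smooth curve defined by the first $n+m-1$ forms.

For each of the $3n+m$ components $\iota_j$ of $\iota$, choose $c_j\in K^\times$ with the following properties:
\begin{itemize}
\item $\iota_j$ is not identically $c_j$ on any component of $\Gamma$;
\item $\iota_j\ne c_j$ at every zero of the system;
\item if $\iota_j$ is given by $\pi_1$ or $\pi_2$, the fiber of that function over $c_j$ is reduced.
\end{itemize}
Only countably many values are excluded. Let $P_0$ be the form of degree $d$ given by $\prod_j(\iota_j-c_j)^d$, and put $f=P_{n+m}/P_0$. This is a meromorphic function on $\Gamma$. Its zeros are the zeros of the system, and its poles are the zeros of $P_0$.

Let $R\ge2$ be an integer, to be chosen below. Put $\Gamma_R=\Gamma\cap\Omega_R$ and
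$$
S=9R^n\big(N_{n-1,m}(d)+N_{n,m-1}(d)\big).
$$
By (T1)--(T3), each of the functions $\iota_j-c_j$, and each function $u_i-c$ with $c\in K^\times$, has at most $S$ isolated zeros on $\Gamma_R$, counted with multiplicity. In particular,
\begin{equation}\label{eq-poles}
f\text{ has at most }(3n+m)\,dS\text{ poles on }\Gamma_R,\text{ counted with multiplicity.}
\end{equation}

\subsection{The skeleton}
Put $\rho=\max_i|v(u_i)|$. The curve $\Gamma_R$ is compact and rig-smooth, and its Berkovich boundary is contained in $\{\rho=R\}$. We use semistable reduction and the slope formula; see \cite{Thu}, \cite[\S5]{GJR} and \cite[\S2 and Theorem 5.15]{BPR}. They provide a skeleton $\Sigma$ of $\Gamma_R$ with the properties below. It is a finite metric graph, together with one infinite ray towards each zero and each pole of $f$.
\begin{itemize}
\item[(S1)] The functions $v(f)$ and $v(u_i)$ are affine with integer slopes on each edge. On the ray towards a point $p$, the slope of $v(f)$ is $\ord_pf$ and the $v(u_i)$ are constant.
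\item[(S2)] At each vertex with $\rho<R$, the outgoing slopes of $v(f)$ add up to zero.
\item[(S3)] The open bounded edges $e$ are the skeleta of disjoint open annuli $\Gamma_e\subset\Gamma_R$. On $\Gamma_e$ the functions $f,u_i$ are invertible, and their valuations factor through the retraction to $e$.
\end{itemize}
Suppose that $v(u_i)$ has slope $\pm b\neq0$ on $e$, and takes the value $v(c)$ at an interior point $\xi$. The Newton polygon shows that $u_i-c$ then has exactly $|b|$ zeros on $\Gamma_e$, with multiplicity, and that they all retract to $\xi$.

For an edge $e$, let $|e|$ be its length and $a_e$ the absolute value of the slope of $v(f)$. Let $b_{e,i}$ be the absolute value of the slope of $v(u_i)$, and put $b_e=\sum_ib_{e,i}$. By the preceding paragraph, for each $\tau\in[-R,R]$ the sum of $b_{e,i}$ over the open edges on which $v(u_i)$ takes the value $\tau$ is at most $S$. Integrating over $\tau$, we obtain
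\begin{equation}\label{eq-length}
b_e\le nS\quad\text{for all }e,\qquad\qquad \sum_{e\text{ bounded}}b_e|e|\le2nRS .
\end{equation}

Choose $\theta\in(0,1)$ such that no $v(u_i)$ takes a value in $\pm\theta+\ZZ$ at a vertex. A \emph{sample} is a point $\xi\in\Sigma$ with $\rho(\xi)\in\{1+\theta,2+\theta,\ldots,R-1+\theta\}$.

\begin{lem}\label{lem-samples}
There is a positive integer $J\le\poly(d)$, depending only on $n,m,d$, such that the values of $v(f)$ at the samples are covered by $J$ intervals of length $JR$.
\end{lem}

\begin{proof}
Fix $c\in K$ with $v(c)=\theta$. For $j\in\{1,\ldots,n\}$ and each sign, we define a Tate set $Y_{j,\pm}\subset M_{n-1,m+n+1}$ of degree $d$. Its torus coordinates are $u_i'$ for $i\ne j$, and its other coordinates are $w$, $z=(z_1,\ldots,z_n)$ and $y$. We put $u_j'=c^{\pm1}$. Regarding the $P_i$ as polynomials in the components of $\iota$, we write
$$
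\widetilde P_i=P_i(z_1u'_1,\ldots,z_nu'_n,\pi(u'_1),\ldots,\pi(u'_n),w).
$$
The equations of $Y_{j,\pm}$ are the homogenizations of
$$
\widetilde P_1=\cdots=\widetilde P_{n+m-1}=0,\qquad y\widetilde P_0=\widetilde P_{n+m}.
$$
If $z=q^\lambda$, then $\pi(z_iu'_i)=\pi(u'_i)$. So, away from the zeros of $P_0$, the substitution $u=q^\lambda u'$ identifies the fiber of $Y_{j,\pm}$ over $q^\lambda$ with the graph of $f$ on $\Gamma\cap\{u_j=q^{\lambda_j}c^{\pm1}\}$.

Let $\xi$ be a sample. For some $j$, some sign and some integer $k$ we have $v(u_j(\xi))=\pm(k+\theta)$. By the choice of $\theta$, the point $\xi$ is interior to a bounded edge $e$ with $b_{e,j}\ne0$. Hence there is a point $p\in\Gamma_e$ retracting to $\xi$ with $u_j(p)=(q^kc)^{\pm1}$. It is isolated in $\Gamma\cap\{u_j=u_j(p)\}$, and $v(f(p))=v(f(\xi))$.

Write $u(p)=q^\lambda u'$ with $\|\lambda\|\le R$, $\|v(u')\|\le1$ and $u'_j=c^{\pm1}$. Then $(u',w(p),q^\lambda,f(p))$ is a point of $Y_{j,\pm}\cap\Omega_1$ satisfying conditions (a) and (b) of Proposition~\ref{prop-clusters}. That proposition is available by $(\mathrm B_{n-1})$. Applying it to the $2n$ sets $Y_{j,\pm}$ proves the lemma.
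\end{proof}

\subsection{Counting the zeros}
Since $J$ does not depend on $R$, we may now take $R=J+2$.

Orient each edge with $a_e\ne0$ in the direction in which $v(f)$ decreases, and give it capacity $a_e$. There are no oriented cycles. By (S2), the incoming and outgoing capacities agree at each vertex with $\rho<R$.

We attach an oriented path to each of the $\nu$ zeros of $f$ in $\Omega_1$, one zero at a time. The path enters along the ray of that zero, and continues along edges whose capacity is not yet used up. It stops when it reaches a vertex with $\rho=R$ or leaves along a ray towards a pole. In this way each edge $e$ is used by at most $a_e$ paths. By \eqref{eq-poles}, at least $\nu-(3n+m)dS$ of the paths reach $\rho=R$.

Consider one of these paths. It starts where $\rho\le1$, so it passes through samples at each of the $J+1$ levels $1+\theta,\ldots,R-1+\theta$. By Lemma~\ref{lem-samples}, two samples at different levels have values of $v(f)$ differing by at most $JR$. Along the part of the path between them, $v(f)$ is monotone and $\rho$ changes by at least $1$. With respect to arc length on this part, we therefore have
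$$
\int a_e\le JR,\qquad \int b_e\ge1 .
$$
Call a bounded edge \emph{slow} if $a_e\le2JR\,b_e$. The edges that are not slow contribute at most $1/2$ to the second integral. Thus the slow edges of the path satisfy $\sum b_e|e|\ge1/2$.

We sum this over all the paths that reach $\rho=R$, and use \eqref{eq-length}:
$$
\frac{\nu-(3n+m)dS}{2}\ \le\sum_{e\text{ slow}}a_eb_e|e|\ \le\ 2JR\sum_{e\text{ slow}}b_e^2|e|\ \le\ 4n^2JR^2S^2 .
$$
Each of $J$, $R$ and $S$ is at most $\poly(d)$, and hence so is $\nu$. This completes the induction and the proof of Theorem~\ref{thm-bezout}.\qed

\section{Interpolation of algebraic points}\label{sec-interp}

\subsection{Situation}\label{sub-interp-sit}
Let $F_0,g,h$ be as in Theorem~\ref{thm-main}, and let $T$ be given by \eqref{eq-T}. We will use Liouville's inequality: a non-zero $\beta\in K$ of degree at most $g$ over $F_0$ and height at most $h'$ satisfies $\big|\log|\beta|\big|\le gh'$.

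Let $Y\subset M_{n,m}$ be a Tate set of degree $d$, and fix $R\ge1$. Put
$$
\zeta=(q^Ru_1,\ldots,q^Ru_n,\;q^Ru_1^{-1},\ldots,q^Ru_n^{-1},\;w),\qquad x=q^{-T}(w_1,\ldots,w_k).
$$
For $j=0,1$, let $\DD_j$ be the closed disc of radius $|q|^{-j}$, and let $Y_j=Y\cap\zeta^{-1}(\DD_j^{2n+m})$. The map $\zeta$ identifies $Y_j$ with a closed analytic subset of this polydisc, and $Y_j\subset\Omega_{R+j}$. Affine-linear equations in $\zeta$ define Tate sets of degree $2$.

\subsection{Noether normalization}
We use the following standard form of Noether normalization \cite[\S\S6.1.2, 6.3.5]{BGR}. Let $Z\ne\emptyset$ be a closed analytic subset of dimension $e$ of the unit polydisc. Let $\ell$ consist of $e$ linear forms with coefficients in the valuation ring $K^\circ$. If the reduction of $\ell$ belongs to a suitable dense Zariski open set, then $\ell\colon Z\to\DD_0^e$ is finite and surjective. The same holds for $\DD_1$ by rescaling. The residue field of $K$ is infinite, so a single $\ell$ can be chosen for finitely many $Z$.

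\begin{lem}\label{lem-noether}
Let $e\ge1$, and let $Z$ be the union of the $e$-dimensional components of $Y_1$, with its reduced structure. There are linear forms $\ell=(\ell_1,\ldots,\ell_e)$ in $\zeta$ over $K^\circ$ and an integer $\delta\le\poly(d,R)$ with the following property. Every analytic function on $Z$ bounded by $1$ satisfies a monic equation of degree $\delta$ whose coefficients are analytic functions of $\ell$ bounded by $1$ on $\DD_1^e$.
\end{lem}

\begin{proof}
We may assume that $Z\neq\emptyset$. Choose $\ell$ so that $Z\to\DD_1^e$ is finite. After a small perturbation, which does not change its reduction, $\ell$ is \'etale at some smooth point of each component of $Z$. Let $\delta$ be the sum of the degrees of the components over $\DD_1^e$.

For general $c\in\DD_1^e$, the fiber $Z\cap\{\ell=c\}$ consists of $\delta$ distinct points, none of which lies on a component of $Y_1$ of another dimension. These are isolated points of the Tate set $Y\cap\{\ell=c\}$. So $\delta\le\poly(d,R)$ by Theorem~\ref{thm-bezout}.

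On each component, the minimal polynomial of a function bounded by $1$ has coefficients bounded by $1$ \cite[\S6.2.2]{BGR}. Take the product of these polynomials and multiply it by a power of the variable.
\end{proof}

\subsection{Interpolation by a hypersurface}
Let $A_0$ be $\ZZ$ or $\Bbbk[t]$, according to the choice of $F_0$. The \emph{size} of a non-zero polynomial over $A_0$ is, respectively, the logarithm of the largest archimedean absolute value of its coefficients, or the largest degree of its coefficients.

\begin{lem}\label{lem-siegel}
Let $D\ge1$, $D'=(e+1)D$ and $\mu=(D+1)^{e+1}$. Suppose given $s$ points of $K^{e+1}$, each of degree at most $g$ and height at most $h$, with $2gs<\mu$. Then there is a non-zero polynomial over $A_0$ vanishing at all of them, of degree at most $D$ in each variable and of size at most $D'(1+h)$.
\end{lem}

\begin{proof}
This is Siegel's lemma. Over $\QQ$, the vanishing conditions and their conjugates are at most $gs$ linear equations. They define a rational subspace $W$ of dimension greater than $gs$. Its logarithmic height $h(W)$ is at most $gs(D'h+\frac12\log\mu)$. By \cite{BV}, $W$ contains a non-zero integer vector of size at most $h(W)/\dim W$. It remains to note that $\log\mu\le D'$.

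Over $\Bbbk(t)$, we look for coefficients of degree at most $j=\lfloor D'h\rfloor$. These form a space of dimension $\mu(j+1)$ over $\Bbbk$. The value at each point lies in the Riemann--Roch space of an effective divisor of degree at most $g(j+D'h)$. That space has dimension at most $g(j+D'h)+g\le2g(j+1)$. There are thus more unknowns than conditions.
\end{proof}

\begin{prop}\label{prop-hypersurface}
Let $1\le e<k$. Let $\cP\subset Y_0$ be a finite set of points $p$ such that $\dim_pY=e$ and $x(p)$ has degree at most $g$ and height at most $h$. For any $e+1$ of the functions $x_i$, there is a non-zero polynomial in these functions, of degree at most $\poly(d,R,g,T)$, that vanishes on $\cP$.
\end{prop}

\begin{proof}
We may assume that $\cP\ne\emptyset$, and in this proof we write $x$ for the $e+1$ chosen functions. Take $Z,\ell,\delta$ from Lemma~\ref{lem-noether}, so that $\cP\subset Z$. Put
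$$
D=2g\delta^{e+1}\big(5(e+1)T\big)^e,\qquad D'=(e+1)D,\qquad L=5TD',\qquad r=\delta^{e+1}L^e .
$$
Then $2gr=D^{e+1}<\mu=(D+1)^{e+1}$.

The functions $\varphi_i=q^{T+1}x_i$ are bounded by $1$ on $Z$. Reducing by their monic equations, we can write each monomial $x^\alpha$ of degree at most $D$ in each variable as
$$
q^{(T+1)D'}x^\alpha=\sum_{0\le\beta_i<\delta}a_{\alpha\beta}(\ell)\,\varphi^\beta\quad\text{on }Z,
$$
with $a_{\alpha\beta}$ bounded by $1$ on $\DD_1^e$. On $\DD_0^e$, the function $a_{\alpha\beta}$ agrees modulo $q^L$ with a polynomial over $K^\circ$ of degree less than $L$.

For $p\in\cP$, let $\omega(p)\in(K^\circ)^r$ be the vector of values at $p$ of the functions $\ell^\gamma\varphi^\beta$ with $0\le\gamma_i<L$ and $0\le\beta_i<\delta$. We have just shown that there is a matrix $\Phi$ over $K^\circ$, independent of $p$, with
\begin{equation}\label{eq-approx}
q^{(T+1)D'}\big(x(p)^\alpha\big)_\alpha\equiv\Phi\,\omega(p)\pmod{q^L}.
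\end{equation}
Since $K^\circ$ is a valuation ring, the module spanned by the $\omega(p)$ is free of some rank $s\le r$. By Nakayama's lemma it is spanned by $\omega(p_1),\ldots,\omega(p_s)$ for suitable $p_i\in\cP$. Let $Q$ be the polynomial given by Lemma~\ref{lem-siegel} for $x(p_1),\ldots,x(p_s)$. Its coefficients lie in $A_0\subset K^\circ$.

Let $p\in\cP$. Write $\omega(p)$ as a $K^\circ$-linear combination of the $\omega(p_i)$ and use \eqref{eq-approx}. This gives
$$
v\big(Q(x(p))\big)\ge L-(T+1)D'\ge3TD' .
$$
On the other hand, $Q(x(p))$ has degree at most $g$ and height at most
$$
D'(1+h)+D'h+\log\mu\le2D'(1+h).
$$
If it were non-zero, Liouville's inequality and \eqref{eq-T} would give $v(Q(x(p)))\le2TD'$. Hence $Q(x(p))=0$.
\end{proof}

\section{Proof of the counting theorems}\label{sec-count}

\subsection{The general counting theorem}
We keep the notation of \S\ref{sub-interp-sit}.

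\begin{thm}\label{thm-general}
Let $X'=x(Y_0)\subset K^k$. Then $\#(X')^\tran(g,h)\le\poly(d,R,g,T)$.
\end{thm}

\begin{proof}
It is enough to bound the cardinality of a finite subset $\mathcal X\subset(X')^\tran(g,h)$.

\medskip\noindent{\sc Step 1.} \emph{Reduction to finite fibers.}
After dividing $\mathcal X$ into at most $n+m+1$ parts, we may assume that the fibers of $x\colon Y_0\to K^k$ over its points all have the same dimension. Choose linear forms $\ell$ in $\zeta$ giving a Noether normalization of all these fibers. Each of the fibers then meets $\{\ell=0\}$ in a non-empty finite set.

Replace $Y$ by $Y\cap\{\ell=0\}$. This can only shrink $X'$ and $(X')^\alg$. Over each point of $\mathcal X$ we can now choose a point of $Y_0$ which is isolated in its fiber under $x$. Let $\cP$ be the set of the chosen points. Note that $\dim_pY\le k$ for all $p\in\cP$.

\medskip\noindent{\sc Step 2.} \emph{Induction on the local dimension.}
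We bound $\#\cP$, for all such pairs $(Y,\cP)$, by induction on $e=\max_{p\in\cP}\dim_pY$. If $e=0$, then $\cP$ consists of isolated points and Theorem~\ref{thm-bezout} applies.

Let $e\ge1$. By induction we may discard the points with $\dim_pY<e$. If $e=k$, put $W=K^k$. Otherwise apply Proposition~\ref{prop-hypersurface} to each set of $e+1$ coordinates, and let $W\subset K^k$ be the common zero set of the resulting polynomials. In both cases $\dim W\le e$, since any $e+1$ coordinates are algebraically dependent on $W$. Adding the equations of $W$ to those of $Y$ gives a Tate set $Y'$ of degree $\poly(d,R,g,T)$ containing $\cP$.

We claim that $\dim_pY'<e$ for all $p\in\cP$. Suppose that $\dim_pY'=e$. Choose $e-1$ hyperplanes through $x(p)$ that cut $W$ in an algebraic set $W_1$ of dimension at most $1$. Then $Y'\cap x^{-1}(W_1)$ has dimension at least $1$ at $p$. So it receives a non-constant analytic map from a small disc, passing through $p$ and with image in $Y_0$. The composition of this map with $x$ is non-constant, because $p$ is isolated in its fiber. Its image is an algebraic arc in $X'$ through $x(p)$, which is a contradiction.

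The inductive hypothesis therefore applies to $(Y',\cP)$. There are at most $k$ such steps, so the final bound is polynomial.
\end{proof}

\subsection{Proofs of the statements from the introduction}

\subsubsection{Proof of Theorem~{\rm\ref{thm-main}}}
Let $\mathcal X\subset X^\tran(g,h)$ be finite. Over each of its points, choose a point $(u,w)$ as in Definition~\ref{dfn-tate}. After dividing $\mathcal X$ into at most $2^s$ parts, we may assume that $\psi$ is a conjunction of conditions $|P|\le|Q|$ and $|P|<|Q|$.

Only finitely many points have been chosen. So each strict inequality can be replaced by two weak inequalities which imply it and still hold at these points:
$$
|P|\le|\e Q|,\qquad |\e'|\le|Q|,\qquad\text{where } 0<|\e|<1\text{ and }\e'\ne0 .
$$
Each weak inequality $|P|\le|Q|$ is in turn equivalent to the equation $P=w'Q$, with a new variable $w'$ subject to $|w'|\le1$.

Rescale $w_{k+1},\ldots,w_m$ so that they have absolute value at most $1$ at the chosen points. By Liouville's inequality, multiplication by $q^T$ does the same for $w_1,\ldots,w_k$. We obtain a Tate set $Y$ of degree $d$, in a number of variables bounded in terms of $\cF$, with
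$$
\mathcal X\subset x(Y_0)\subset X .
$$
Its coefficients depend on $\mathcal X$, but our bounds do not depend on coefficients. Every algebraic arc in $x(Y_0)$ lies in $X$, so $\mathcal X\subset x(Y_0)^\tran(g,h)$. Now apply Theorem~\ref{thm-general}.\qed

\subsubsection{Proof of Theorem~{\rm\ref{thm-local}}}
Apply Theorem~\ref{thm-main} with $g=1$. For $F_0=\QQ$ we have $\log|q|^{-1}\ge\log p$, and we take $h=k\log H$. For $F_0=\FF_{p^f}(t)$ we have $\log|q|^{-1}\ge1$, and we take $h=k\log_{r_F}H$. In both cases $T\le3+k\log_{r_F}H$.\qed

\subsubsection{Proof of Corollary~{\rm\ref{cor-torus}}}
By Liouville's inequality, the points to be counted lie in
$$
X=\pi^{-1}(V)\cap\{\|v(u)\|\le T\}.
$$
This set is Tate-definable of format $2n$, degree $d$ and radius $T$. By Theorem~\ref{thm-main}, it suffices to show that $X^\alg=\emptyset$.

Suppose that $X$ contains an algebraic arc, and let $W\subset\Gm^n$ be its Zariski closure. This is an irreducible curve. Then $W^\an$ is irreducible as well, so $W\subset\pi^{-1}(V)$. At some point of the smooth projective model of $W$, with local parameter $s$, we have
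$$
u_i=c_is^{a_i}(1+O(s)),\qquad c\in(K^\times)^n,\quad a\in\ZZ^n\setminus\{0\}.
$$
Fix $b\in K^\times$, substitute $s=bq^j$, and let $j\to\infty$. The points $q^{-ja}u$ lie in the closed set $\pi^{-1}(V)$ and converge to $(c_ib^{a_i})_i$. As $b$ is arbitrary, $V$ contains a translate of the image of the non-zero homomorphism $(a_1,\ldots,a_n)\colon E\to E^n$. This contradicts the hypothesis on $V$.\qed

\end{document}
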